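\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypergroups}[theorem]{Double coset hypergroups}
\newtheorem{densities}[theorem]{Admissible densities}
\newtheorem{choice}[theorem]{The choice of the deformation}
\newtheorem{parabolic}[theorem]{Parabolic subgroups}
\newtheorem{method}[theorem]{Outline of the argument}
\newtheorem{sequences}[theorem]{Fundamental sequences}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Random walks on semisimple Lie groups\\ and their Martin boundaries}
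\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Martin compactification of every irreducible random walk with a continuous, compactly supported step density on a connected semisimple Lie group $G$ with finite center. The rank of $G$ is arbitrary, no invariance under a maximal compact subgroup $K$ is assumed, and the whole positive spectrum is covered, including its critical point. The limits of the Martin kernel are explicit integrals of Perron--Frobenius eigenfunctions over faces of the Furstenberg boundary. For subcritical $K$-biinvariant walks, the Martin compactification of $G/K$ is the join of the visual and the Furstenberg compactification. The proof deforms the walk by positive semicharacters of double coset hypergroups and compares the result, by means of relative entropy, with the deformation by the Green function.
\end{abstract}

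\noindent\textbf{Mathematics Subject Classification:} Primary: 60J50; Secondary: 60B15, 31C35, 43A62, 22E46.

\section{Introduction}

The Martin boundary of a transient random walk on a group consists of the limits, as $x\to\infty$, of the quotients $\cK(g,x)=\cG(g^{-1}x)/\cG(x)$ of its Green function. It was found for $\mathbb Z^d$ by Ney and Spitzer \cite{NS}, and in negative curvature by Ancona \cite{A}. Semisimple groups of higher rank combine both geometries, and here the problem goes back to Dynkin's work \cite{D} on $SL(d,\mathbb C)/SU(d)$. The minimal positive harmonic functions were described by Karpelevich \cite{Ka} and Furstenberg \cite{F}. For Brownian motion on a symmetric space $G/K$, the full compactification was obtained by Guivarc'h, Ji and Taylor \cite{GJT}, with the help of Green function estimates of Anker and Ji \cite{AJ}. For random walks, \cite{GJT} treats $K$-biinvariant steps at the critical point of the positive spectrum. R\'emy and Trojan \cite{RT} have since handled isotropic walks on affine buildings. To our knowledge, for Lie groups of higher rank the problem has remained open for biinvariant walks away from the critical point, which includes the ordinary Green function of a probability measure, and for general steps without biinvariance.

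The purpose of this paper is to solve the problem in both cases, for all continuous densities $p$ with compact, generating support. Our starting point is an idea of R\"osler and Voit \cite{RV}, which builds on \cite{V}. They multiply a convolution structure by a positive semicharacter, obtain again a probability preserving convolution, and in this way carry limit theorems from a Euclidean space to biinvariant walks on a complex group. One semicharacter suffices for their purpose. We use all of them, one for each direction at infinity, and we show that the method survives the loss of biinvariance. There are four steps.

\begin{enumerate}
\item[(1)] The positive semicharacters $\varphi_\lambda$ of the hypergroup $G/\!/K$ are indexed by a Cartan subspace $\fa$. The integral of $\varphi_\lambda$ against the $n$-th convolution power of $p$ is comparable to $\chi(\lambda)^n$, where $\log\chi$ is smooth and strictly convex.
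\item[(2)] For a unit vector $\theta$ in the Weyl chamber, let $\lambda(\theta)$ maximize $\ip\lambda\theta$ on $\{\chi\le1\}$. The deformation by $\varphi_{\lambda(\theta)}$ obeys a law of large numbers with drift in the direction $\theta$. This gives the exponential decay rate of $\cG$.
\item[(3)] A limit of $\cG(g^{-1}x_jg')/\cG(x_j)$ is harmonic in both variables and has the symmetries of a parabolic subgroup. Using the semicharacters of the Levi factor, we show that such a function is determined by its growth exponent along $\theta$.
\item[(4)] We compare the deformation of the walk by $\cG$ with its deformation by an exponential. By (2), their relative entropy is sublinear in the distance. A bounded martingale then identifies the exponent needed in (3).
\end{enumerate}

Together these steps give a two-sided ratio limit theorem for $\cG$ (Theorem \ref{ratio}) and the Martin compactification (Theorem \ref{martin}). For biinvariant walks the answer is the same compactification as for Brownian motion (Corollary \ref{biinv}). No precise asymptotic expansion of $\cG$ is needed, so directions near the walls of the chamber cause no extra difficulty.

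Section 2 contains the deformations and steps (1) and (2). Section 3 is devoted to step (3). In Section 4 we carry out step (4) and derive the limit theorems.

\section{Deformations by positive semicharacters}

Throughout, $G$ is a connected noncompact semisimple Lie group with finite center and Iwasawa decomposition $G=NAK$. We identify the Lie algebra $\fa$ of $A$ with its dual by the Killing form. Let $\Pi$ be the set of simple roots, $C$ the closed positive chamber, $W$ the Weyl group, and $\rho$ the half sum of the positive roots with multiplicities. Let $M$ be the centralizer of $A$ in $K$, and $\bar N$ the group opposite to $N$. Define $A(g)\in\fa$ and $\kappa(g)\in C$ by $g\in Ne^{A(g)}K$ and $g\in Ke^{\kappa(g)}K$, and put $|g|=|\kappa(g)|$. Then
\begin{equation}\label{lip}
|A(g)|\le|g|,\qquad |\kappa(bgb')-\kappa(g)|\le|b|+|b'|.
\end{equation}
Haar measures of compact groups have mass one. We write $f\lesssim f'$ if $f\le cf'$ for a constant $c$, and $f\asymp f'$ if also $f'\lesssim f$. For the structure theory we refer to \cite{H1,Kn}.

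\begin{hypergroups}\label{hyper}
The double coset space $G/\!/K\simeq C$ is a commutative hypergroup. Its positive semicharacters are the continuous $K$-biinvariant functions $\varphi>0$ with $\int_K\varphi(gkg')\,dk=\varphi(g)\varphi(g')$. They are exactly the functions
\[
\varphi_\lambda(g)=\int_K e^{\ip{\rho+\lambda}{A(kg)}}\,dk\qquad(\lambda\in\fa);
\]
see \cite{F,Ka,GJT}. One has $\varphi_\lambda=\varphi_{\lambda'}$ if and only if $\lambda'\in W\lambda$, and $\varphi_\lambda(g^{-1})=\varphi_{-\lambda}(g)$. By \cite{NPP} there is a $d\ge0$ such that
\begin{equation}\label{sph}
e^{\ip{\lambda-\rho}H}\lesssim\varphi_\lambda(e^H)\lesssim(1+|H|)^d\,e^{\ip{\lambda-\rho}H}\qquad(\lambda,H\in C),
\end{equation}
with constants depending on $\lambda$. By $W$-invariance, the lower bound holds for all $\lambda\in\fa$.

The map $\mu\mapsto\varphi_\lambda\mu$ carries the convolution of biinvariant measures into that of a deformed hypergroup \cite{V,RV}. If $\int\varphi_\lambda\,d\mu=1$, the measures $\varphi_\lambda\mu^{*n}$ are therefore the laws of a random walk on this hypergroup. Proposition \ref{perron} provides a substitute when $\mu$ is not biinvariant.
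\end{hypergroups}

\begin{densities}\label{dens}
We call $p\ge0$ \emph{admissible} if it is continuous with compact support and $U=\{p>0\}$ generates $G$ as a semigroup. The total mass of $p$ is arbitrary. We fix such a $p$ and denote its convolution powers by $p_n$. Then
\begin{equation}\label{pos}
p_n>0\ \text{ on any given compact set, for all large }n.
\end{equation}
Indeed, $\{p_n>0\}=U^n$, and some $U^m$ is a neighborhood of $e$. As $G$ is connected, the open sets $U^{mk}$ increase to $G$. So do the sets $U^{r}U^{mk}$ for each fixed $r$.

Put
\[
Pf(g)=\int_G f(gy)p(y)\,dy,\qquad \check Pf(g)=\int_G f(gy^{-1})p(y)\,dy .
\]
Thus $\check P$ is the operator $P$ of the admissible density $\check p(y)=p(y^{-1})$. A continuous $f$ is \emph{harmonic} if $Pf=f$, and \emph{coharmonic} if $\check Pf=f$. Both properties are preserved by left translations.
\end{densities}

\begin{lemma}\label{harnack}
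Let $f\ge0$ be harmonic or coharmonic, and let $B\subset G$ be compact. Then $f(gb)\asymp f(g)$ for $g\in G$, $b\in B$, with constants independent of $f$. If $f\neq0$, then $f>0$, and $f(gb)/f(g)\to1$ as $b\to e$, uniformly in $f$ and $g$.
\end{lemma}

\begin{proof}
Let $f$ be harmonic. By (\ref{pos}) there are $n$ and $c$ with $p(b^{-1}y)\le c\,p_n(y)$ for all $b\in B\cup B^{-1}$ and $y\in G$. For such $b$,
\[
f(gb)=\int f(gy)p(b^{-1}y)\,dy\le c\,P^nf(g)=c\,f(g).
\]
This proves the first claim and the positivity. For $b$ near $e$ we then get $|f(gb)-f(g)|\lesssim f(g)\,\|p(b^{-1}\cdot)-p\|_1$. For coharmonic $f$, use $\check p$.
\end{proof}

Let $E_\lambda$ be the space of continuous functions on $G$ with
\[
f(nme^Hg)=e^{\ip{\rho+\lambda}H}f(g)\qquad(n\in N,\ m\in M,\ H\in\fa).
\]
Restriction to $K$ identifies it with the Banach space $C(M\backslash K)$.

\begin{proposition}\label{perron}
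For each $\lambda\in\fa$ there are a number $\chi(\lambda)>0$ and a positive $u_\lambda\in E_\lambda$, unique up to a factor, with $Pu_\lambda=\chi(\lambda)u_\lambda$. Moreover:
\begin{enumerate}
\item[\rm(i)] $\int\varphi_\lambda p_n\,dy\asymp\chi(\lambda)^n$, with constants independent of $n$.
\item[\rm(ii)] $\chi$ is real analytic and $W$-invariant. The function belonging to $\check p$ is $\lambda\mapsto\chi(-\lambda)$.
\item[\rm(iii)] $\log\chi$ is strictly convex, has its minimum at $0$, and tends to $\infty$ at infinity.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $P$ preserves $E_\lambda$, and the formula $Pf(k)=\int f(y)p(k^{-1}y)\,dy$ shows that it is compact there. By (\ref{pos}), its large powers map nonzero functions $f\ge0$ to strictly positive ones. The Krein--Rutman theorem yields $u_\lambda$ and shows that $\chi(\lambda)$ is an isolated, algebraically simple eigenvalue. As an operator on $C(M\backslash K)$, $P$ depends analytically on $\lambda$. Hence so does $\chi$.

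We have $u_\lambda(g)\asymp e^{\ip{\rho+\lambda}{A(g)}}$. Integrating $P^nu_\lambda(k)=\chi(\lambda)^nu_\lambda(k)$ over $K$ gives (i). The rest of (ii) follows from (i) and the symmetries of $\varphi_\lambda$.

For (iii), let $\lambda_1\ne\lambda_2$ have midpoint $\lambda$, and put $f=(u_{\lambda_1}u_{\lambda_2})^{1/2}\in E_\lambda$. Choose $n$ such that $kU^n$ is a neighborhood of $e$ for every $k\in K$. The quotient $u_{\lambda_1}/u_{\lambda_2}$ is not constant on any neighborhood of $e$. So the Cauchy--Schwarz inequality for $P^nf(k)$ is strict for every $k$, and by compactness
\[
P^nf\le(1-\delta)\bigl(\chi(\lambda_1)\chi(\lambda_2)\bigr)^{n/2}f
\]
for some $\delta>0$. Since $f\asymp u_\lambda$, iteration gives $\chi(\lambda)^2<\chi(\lambda_1)\chi(\lambda_2)$. The remaining claims follow because $0$ is the barycenter of every $W$-orbit.
\end{proof}

\begin{choice}\label{choice}
From now on we assume $\chi(0)\le1$. We call $p$ \emph{subcritical} if $\chi(0)<1$ and \emph{critical} if $\chi(0)=1$. A probability density is always subcritical, since $1\in E_{-\rho}$ gives $\chi(-\rho)=1$. By Herz's principle of majorization, $\chi(0)$ is the spectral radius of $P$ on $L^2(G)$. Thus, for a probability density $p$, our assumption covers $rp$ for all $0<r\le1/\chi(0)$, which is the whole positive spectrum.

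For a unit vector $\theta\in C$, let $\lambda(\theta)$ be the point of $\{\chi\le1\}$ at which $\ip\lambda\theta$ is maximal. It is unique by strict convexity, and $\chi(\lambda(\theta))=1$. Comparing $\lambda(\theta)$ with its reflections, we see that $\lambda(\theta)\in C$, and that $\lambda(\theta)$ is orthogonal to every root which is orthogonal to $\theta$. In the critical case $\lambda(\theta)=0$. In the subcritical case
\begin{equation}\label{drift}
\nabla\log\chi(\lambda(\theta))=\beta\theta\quad\text{for some }\beta>0,
\end{equation}
so that $\lambda(\theta)$ determines $\theta$.

We also need coharmonic functions. Let $\chi(\lambda)=1$, let $w\in K$ represent an element of $W$, and let $\check u$ denote the eigenfunctions belonging to $\check p$. By Proposition \ref{perron}(ii),
\begin{equation}\label{vdef}
v(g)=\check u_{-w\lambda}(wg)
\end{equation}
is positive and coharmonic. It is left invariant under $M$ and $w^{-1}Nw$, and $v(e^Hg)=e^{\ip{w^{-1}\rho-\lambda}H}v(g)$. For the longest element of $W$ we denote this function by $v_\lambda$. Thus
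\begin{equation}\label{vlambda}
v_\lambda(\bar ne^Hg)=e^{-\ip{\rho+\lambda}H}v_\lambda(g)\qquad(\bar n\in\bar N,\ H\in\fa).
\end{equation}
\end{choice}

\begin{example}
If $p$ is $K$-biinvariant, then $u_\lambda=e^{\ip{\rho+\lambda}{A(\cdot)}}$ and $\chi(\lambda)=\int\varphi_\lambda p\,dy$. Suppose in addition that $G$ is complex and that $p$ has mass one. Let $\sigma$ be the Euclidean counterpart of $p$ constructed in \cite{RV}, a probability measure on the tangent space of $G/K$. Then $\chi(\lambda)=\int e^{\ip{\lambda-\rho}x}\,d\sigma(x)$. So $\{\chi\le1\}-\rho$ is the section by $\fa$ of the convex body which Ney and Spitzer attach to a Euclidean walk.
\end{example}

We turn to the Green function $\cG=\sum_{n\ge1}p_n$.

\begin{proposition}\label{green}
\begin{enumerate}
\item[\rm(i)] $\cG$ is finite, positive and continuous, and $\cG=p+p*\cG=p+\check P\cG$.
\item[\rm(ii)] $\cG(bxb')\asymp\cG(x)$ for $x\in G$ and $b,b'$ in a compact set. Moreover, $\cG(bxb')/\cG(x)\to1$ as $b,b'\to e$, uniformly in $x$.
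\item[\rm(iii)] $\cG\lesssim v$ for every positive coharmonic function $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $\lambda\in C$ with $\chi(\lambda)=1$. The harmonic function $u=u_\lambda$ is not constant, and $G$ has no nontrivial positive characters. So some left translate $u'$ of $u$ is not proportional to $u$. Scale $u'$ so that $u-u'$ changes sign, and put $s=\min(u,u')$. Then $Ps\le s$. If $s$ were harmonic, $u-s$ would contradict Lemma \ref{harnack}. Hence $s-Ps\ge0$ is continuous and nonzero, and
\[
\int(s-Ps)(gy)\,\cG(y)\,dy\le s(g)\qquad(g\in G).
\]
Thus $\cG$ is locally integrable. The identities in (i) are clear, and they imply continuity. Positivity follows from (\ref{pos}).

(ii) We have $\check P^n\cG\le\cG$ for all $n$, and $\check P\cG=\cG$ outside the support of $p$. So the proof of Lemma \ref{harnack} applies to right translations for $x$ outside a compact set. For the other $x$, use continuity and positivity. For left translations, replace $p$ by $\check p$.

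(iii) Choose $c$ with $\cG\le cv$ on the support of $p$. The partial sums of $\cG$ satisfy $\cG_{n+1}=p+\check P\cG_n$, and $\cG_n\le cv$ follows by induction.
\end{proof}

\begin{proposition}\label{decay}
Let $p$ be subcritical. If $H_j\in C$, $|H_j|\to\infty$ and $H_j/|H_j|\to\theta$, then
\[
\log\cG(e^{H_j})=-\ip{\rho+\lambda(\theta)}{H_j}+o(|H_j|).
\]
\end{proposition}

\begin{proof}
Put $\lambda=\lambda(\theta)$. The upper bound follows from $\cG\lesssim v_\lambda$ and (\ref{vlambda}).

For the lower bound, consider the deformed measures $\pi_n=\varphi_\lambda p_n\,dy$. Their masses are $\asymp1$ by Proposition \ref{perron}(i). Since $|y|\lesssim n$ on the support of $p_n$, (\ref{sph}) gives, for each $\eta\in\fa$,
\[
\int e^{\ip\eta{\kappa(y)}}\,d\pi_n(y)\lesssim n^d\int\varphi_{\lambda+\eta}\,p_n\,dy\lesssim n^d\chi(\lambda+\eta)^n .
\]
By (\ref{drift}), $\log\chi(\lambda+\eta)=\ip\eta{\beta\theta}+o(|\eta|)$. Apply Chebyshev's inequality with small positive and negative multiples $\eta$ of the vectors of a basis. We obtain a law of large numbers: for each $\varepsilon>0$, the sets
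\[
S_n=\{y:\ |\kappa(y)-n\beta\theta|\le\varepsilon n\}
\]
satisfy $\pi_n(G\setminus S_n)\to0$. Hence $\pi_n(S_n)\gtrsim1$ for large $n$.

In the following, $c$ denotes constants independent of $\varepsilon$, and $n$ is large. The density of Haar measure in Cartan coordinates is $\lesssim e^{2\ip\rho H}$. So $S_n$ has measure at most $\exp(2n\ip\rho{\beta\theta}+c\varepsilon n)$. By (\ref{sph}), $\varphi_\lambda\le\exp(n\ip{\lambda-\rho}{\beta\theta}+c\varepsilon n)$ on $S_n$. Consequently there is a $y_n\in S_n$ with
\[
\cG(y_n)\ge p_n(y_n)\ge\exp\bigl(-n\ip{\rho+\lambda}{\beta\theta}-c\varepsilon n\bigr).
\]
Repeated use of Proposition \ref{green}(ii) shows that
\[
|\log\cG(x)-\log\cG(y)|\le c\,(1+|\kappa(x)-\kappa(y)|)\qquad(x,y\in G).
\]
Take $x=e^{H_j}$ and $y=y_n$ with $n=\lfloor|H_j|/\beta\rfloor$. Let $j\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Harmonic functions with parabolic symmetry}

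In this section we construct the candidates for the limits of the Green function and characterize them by their symmetries.

\begin{parabolic}\label{parab}
For a proper subset $I\subset\Pi$, let $\fa^I$ be the span of $I$ and $\fa_I$ its orthogonal complement. Write $\rho=\rho^I+\rho_I$ accordingly. Let $L_I$ be the centralizer of $\fa_I$ in $G$, and $K_I=K\cap L_I$. Let $N_I\subset N$ and $\bar N_I\subset\bar N$ be the unipotent radicals of the two corresponding parabolic subgroups with Levi factor $L_I$. Both are normalized by $L_I$, and
\[
G=N_IL_IK=\bar N_IL_IK .
\]
The space $L_I/K_I$ is the product of $\fa_I$ and a symmetric space of noncompact type. Hence (\ref{lip}) also holds for the Cartan projection of $L_I$. By \ref{hyper}, the positive semicharacters of $L_I/\!/K_I$ are the functions
\begin{equation}\label{levi}
l\longmapsto\int_{K_I}e^{\ip{\rho+\lambda'}{A(kl)}}\,dk\qquad(\lambda'\in\fa).
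\end{equation}
For $\lambda'\in\fa$ we put $f_{I,\lambda'}(g)=\int_{K_I}u_{\lambda'}(kg)\,dk$. Then $Pf_{I,\lambda'}=\chi(\lambda')f_{I,\lambda'}$.

Now fix a unit vector $\theta\in C\cap\fa_I$, and let $\lambda=\lambda(\theta)$. Note that $\lambda\in\fa_I$. We consider the condition
\begin{equation}\label{exponent}
f(e^{t\theta}g)=e^{t\ip{\rho+\lambda}\theta}f(g)\qquad(t\in\mathbb R,\ g\in G).
\end{equation}
It holds for $f_{I,\lambda}$, since $e^{t\theta}$ commutes with $K_I$.

There is a $w$ with $w^{-1}Nw=(N\cap L_I)\bar N_I$, and then $w^{-1}\rho=\rho^I-\rho_I$. Let $v_{I,\lambda}$ be the function (\ref{vdef}) for this $w$. We define
\begin{equation}\label{Fdef}
F_{I,\lambda}(g,g')=\int_{K_I}u_\lambda(kg)\,v_{I,\lambda}(kg')\,dk .
\end{equation}
\end{parabolic}

The first uniqueness statement uses the extreme ray argument of Choquet and Deny. The point is that the hypergroup $L_I/\!/K_I$ acts from the left, and so commutes with $P$ even if $p$ is not biinvariant.

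\begin{lemma}\label{onesided}
Let $f\ge0$ be harmonic and left invariant under $K_IN_I$. If $p$ is subcritical, assume also (\ref{exponent}). Then $f$ is a multiple of $f_{I,\lambda}$.
\end{lemma}

\begin{proof}
These functions form a convex cone which contains $f_{I,\lambda}$. By Lemma \ref{harnack}, its base $\{f(e)=1\}$ is compact for locally uniform convergence. By the Krein--Milman theorem, we may assume that $f$ is an extreme point of the base.

For $l_0\in L_I$, the function $T_{l_0}f(g)=\int_{K_I}f(l_0kg)\,dk$ again lies in the cone. We claim that $T_{l_0}f\lesssim f$. Write $g=nlk'$ with $n\in N_I$, $l\in L_I$, $k'\in K$, and take Cartan decompositions
\[
l=k_1e^Hk_2,\qquad l_0kl=k_3e^{H'}k_4
\]
in $L_I$. Then $|H-H'|\le|l_0|$, and Lemma \ref{harnack} gives
\[
f(l_0kg)=f(e^{H'}k_4k')\lesssim f(e^Hk_2k')=f(g).
\]
This proves the claim. By extremality, $T_{l_0}f=\omega(l_0)f$ for some number $\omega(l_0)$.

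Evaluation at $e$ gives $\omega(l)=\int_{K_I}f(lk)\,dk$. So $\omega$ is positive, continuous and $K_I$-biinvariant, and
\[
\int_{K_I}\omega(lkl')\,dk=\int_{K_I}T_lf(l'k)\,dk=\omega(l)\omega(l').
\]
Thus $\omega$ is the semicharacter (\ref{levi}) for some $\lambda'\in\fa$. For $g=nlk'$ as above, we have $f(g)\asymp\omega(l)$ by Lemma \ref{harnack}. We also have $f_{I,\lambda'}(g)\asymp\omega(l)$, because $u_{\lambda'}\asymp e^{\ip{\rho+\lambda'}{A(\cdot)}}$. Hence $f\asymp f_{I,\lambda'}$.

Applying $P^n$ for all $n$, we find $\chi(\lambda')=1$. In the critical case this forces $\lambda'=0=\lambda$. In the subcritical case, (\ref{exponent}) gives $\ip{\lambda'}\theta=\ip\lambda\theta$, and so $\lambda'=\lambda$ by the definition of $\lambda(\theta)$. Therefore $f\gtrsim f_{I,\lambda}$, and extremality completes the proof.
\end{proof}

\begin{proposition}\label{twosided}
The nonnegative multiples of $F_{I,\lambda}$ are the only continuous functions $F\ge0$ on $G\times G$ with the following properties:
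\begin{enumerate}
\item[\rm(a)] $F$ is harmonic in the first and coharmonic in the second variable.
\item[\rm(b)] $F(nlg,\bar nlg')=F(g,g')$ for $n\in N_I$, $\bar n\in\bar N_I$ and $l\in L_I$.
\item[\rm(c)] If $p$ is subcritical, $F$ satisfies (\ref{exponent}) in the first variable.
\end{enumerate}
\end{proposition}

\begin{proof}
For $F_{I,\lambda}$, properties (a) and (c) and the invariance under $N_I$ and $\bar N_I$ are immediate from (\ref{Fdef}). The function $\Phi(l)=u_\lambda(lg)v_{I,\lambda}(lg')$ on $L_I$ satisfies
\[
\Phi(nme^Hl)=e^{2\ip{\rho^I}H}\Phi(l)\qquad(n\in N\cap L_I,\ m\in M,\ H\in\fa).
\]
It is thus a density on the flag manifold of $L_I$, and $\int_{K_I}\Phi(kl)\,dk$ does not depend on $l$. This proves (b).

Conversely, let $F\ne0$ satisfy (a)--(c). Then $F>0$ by Lemma \ref{harnack}. Lemma \ref{onesided} applies to
\[
f(g)=\int_{K_I}F(kg,e)\,dk=\int_{K_I}F(g,k^{-1})\,dk .
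\]
By Lemma \ref{harnack} in the second variable, $f(g)\asymp F(g,e)$. Hence $F(\cdot,e)\asymp f_{I,\lambda}$. For $g'=\bar nlk$ with $\bar n\in\bar N_I$, $l\in L_I$, $k\in K$, it follows that
\[
F(g,g')=F(l^{-1}g,k)\asymp F(l^{-1}g,e)\asymp f_{I,\lambda}(l^{-1}g).
\]
So any two nonzero solutions of (a)--(c) are comparable on $G\times G$. Put $c=\inf F/F_{I,\lambda}$. Then $F-cF_{I,\lambda}\ge0$ is a solution which is not comparable to $F_{I,\lambda}$. It must therefore vanish.
\end{proof}

For $\lambda\in C$ and a probability measure $\nu$ on the Furstenberg boundary $K/M$, let
\[
h_{\lambda,\nu}(g)=\int_{K/M}u_\lambda(k^{-1}g)\,d\nu(kM).
\]

\begin{lemma}\label{injective}
The function $h_{\lambda,\nu}$, known up to a positive factor, determines $\lambda\in C$ and $\nu$.
\end{lemma}

\begin{proof}
Average $h_{\lambda,\nu}$ over right translations by $K$, and normalize the result to be $1$ at $e$. This gives the Poisson transform $\int e^{\ip{\rho+\lambda}{A(k^{-1}g)}}\,d\nu(kM)$. Its average over left translations by $K$ is $\varphi_\lambda$, which determines $\lambda\in C$. For $\lambda\in C$ the Poisson transform is injective on measures, by Helgason's theorem on simple parameters \cite{H2}.
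\end{proof}

\section{Limit theorems for Green functions}

We now verify condition (c) of Proposition \ref{twosided} for the limits of the Green function and deduce the main results.

\begin{method}
By Proposition \ref{decay}, the bounded function $\cG/v_{\lambda(\theta)}$ is only subexponentially small in the direction $\theta$. We have to conclude that it is almost constant along this direction. On $\mathbb Z^d$, Foley and McDonald \cite{FM} and Ignatiouk-Robert \cite{IR} obtained conclusions of this kind from a Bernoulli decomposition of the steps, which depends on commutativity.

Instead, we start at the far point and run the reversed walk, deformed by $\cG$. Its relative entropy with respect to the deformation by $v_{\lambda(\theta)}$ is sublinear. So at some time the two deformations nearly agree around the position of the walk. A martingale brings this information back to the starting point.
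\end{method}

\begin{proposition}\label{key}
Let $p$ be subcritical, and let $H_j\in C$ with $|H_j|\to\infty$ and $H_j/|H_j|\to\theta$. Then, for all $g,g'\in G$ and $t\in\mathbb R$,
\[
\frac{\cG(g^{-1}e^{t\theta}e^{H_j}g')}{\cG(g^{-1}e^{H_j}g')}\longrightarrow e^{-t\ip{\rho+\lambda(\theta)}\theta}.
\]
\end{proposition}

\begin{proof}
We abbreviate $\lambda=\lambda(\theta)$, $z=e^{t\theta}$, $x=e^{H_j}$ and $R=|H_j|$, and put
\[
\Gamma=\cG(g^{-1}\cdot),\qquad \psi=\Gamma/v_\lambda .
\]
Proposition \ref{green}(ii) also holds for $\Gamma$, and $\Gamma\asymp\cG$. By Propositions \ref{green}(iii) and \ref{decay},
\begin{equation}\label{psi}
\psi\lesssim1\ \text{ on }G,\qquad \log\psi(xg')\ge-o(R).
\end{equation}
Let $B$ be a compact neighborhood of $\{k^{-1}z^{-1}k:\,k\in K\}$, and fix $m$ such that $p_m>0$ on $B$. Outside a compact set, both $\Gamma$ and $\Gamma(z\,\cdot)$ are fixed by $\check P^m$. For $Y$ outside this set, the two deformations
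\[
Q_Y(y)=\frac{\Gamma(Yy^{-1})}{\Gamma(Y)}\,p_m(y),\qquad V_Y(y)=\frac{v_\lambda(Yy^{-1})}{v_\lambda(Y)}\,p_m(y)
\]
are probability densities in $y$.

Define a Markov chain by $Y_0=xg'$ and $Y_{n+1}=Y_ny^{-1}$, where $y$ has density $Q_{Y_n}$. We run it up to the time $T=\lfloor\delta R\rfloor$, where $\delta>0$ is small and independent of $j$. For $n\le T$ we have $Y_n=xw_n$ with $|w_n|\le c\,(1+\delta R)$, where $c$ does not depend on $\delta$. So $|Y_n|\ge R/2$ for small $\delta$ and large $j$, and the chain is well defined. Since $\Gamma(z\,\cdot)$ is fixed by $\check P^m$ at all these points,
\[
Z_n=\Gamma(zY_n)/\Gamma(Y_n)\qquad(0\le n\le T)
\]
is a martingale. By Proposition \ref{green}(ii) it is bounded uniformly in $j$. Our task is to find the limit of $Z_0$.

\emph{The entropy bound.} Let
\[
D(Y)=\int Q_Y\log\frac{Q_Y}{V_Y}\,dy=\int Q_Y(y)\log\frac{\psi(Yy^{-1})}{\psi(Y)}\,dy\ \ge0 .
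\]
By telescoping and (\ref{psi}),
\[
\sum_{n<T}\mathbb E\,D(Y_n)=\mathbb E\log\psi(Y_T)-\log\psi(Y_0)\le o(R).
\]
We can therefore choose times $n=n_j<T$ with $\mathbb E\,D(Y_n)\to0$. Pinsker's inequality gives
\[
\int\Bigl|\frac{\psi(Yy^{-1})}{\psi(Y)}-1\Bigr|\,V_Y(y)\,dy\le\sqrt{2D(Y)} .
\]
By Lemma \ref{harnack}, $V_Y\gtrsim1$ on $B$, uniformly in $Y$. By the same lemma and Proposition \ref{green}(ii), the functions $y\mapsto\psi(Yy^{-1})/\psi(Y)$ are equicontinuous on $B$. It follows that, at the chosen times,
\begin{equation}\label{flat}
\sup_{k\in K}\Bigl|\frac{\psi(Y_nk^{-1}zk)}{\psi(Y_n)}-1\Bigr|\longrightarrow0\quad\text{in probability}.
\end{equation}

\emph{From left to right translations.} Let $J=\{\alpha\in\Pi:\ip\alpha\theta=0\}$, so that $z$ commutes with $L_J$. We claim that
\[
w_n=\bar nlk\quad\text{with}\quad \bar n\in\bar N_J,\ l\in L_J,\ k\in K,\quad \|\log\bar n\|\le c\,e^{c|w_n|}.
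\]
To see this, write $w_n=\bar n_0e^{H_0}k$ with $\bar n_0\in\bar N$. Then $|\bar n_0|\le2|w_n|$ by (\ref{lip}), so $\|\mathrm{Ad}\,\bar n_0\|\le e^{c|w_n|}$. Now $\log\bar n_0$ is a polynomial function of $\mathrm{Ad}\,\bar n_0$, and the factorization $\bar N=\bar N_J(\bar N\cap L_J)$ is polynomial in exponential coordinates. This proves the claim.

Since $H_j/R\to\theta$, the map $\mathrm{Ad}\,x$ contracts the Lie algebra of $\bar N_J$ by a factor $e^{-c'R}$ with $c'>0$. If $\delta$ is small enough, the element $\xi=x\bar nx^{-1}\in\bar N$ therefore tends to $e$ as $j\to\infty$, uniformly over all paths of the chain. As $z$ commutes with $xl$,
\[
Y_n=\xi xlk,\qquad Y_nk^{-1}zk=\xi zxlk,\qquad zY_n=(z\xi z^{-1}\xi^{-1})\,Y_nk^{-1}zk .
\]
The last identity and Proposition \ref{green}(ii) give $\Gamma(zY_n)=(1+o(1))\,\Gamma(Y_nk^{-1}zk)$. The first two identities and (\ref{vlambda}) give $v_\lambda(Y_nk^{-1}zk)=e^{-t\ip{\rho+\lambda}\theta}v_\lambda(Y_n)$. Hence
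\[
Z_n=(1+o(1))\,e^{-t\ip{\rho+\lambda}\theta}\;\frac{\psi(Y_nk^{-1}zk)}{\psi(Y_n)} .
\]
By (\ref{flat}), $Z_{n_j}\to e^{-t\ip{\rho+\lambda}\theta}$ in probability. Since the martingale is bounded, $Z_0=\mathbb E\,Z_{n_j}$ has the same limit.
\end{proof}

\begin{theorem}\label{ratio}
Let $p$ be admissible with $\chi(0)\le1$, and let $I$ be a proper subset of $\Pi$. Suppose that $H_j\in\fa_I$, that $\ip\alpha{H_j}\to\infty$ for all $\alpha\in\Pi\setminus I$, and that $H_j/|H_j|\to\theta$. Then, locally uniformly on $G\times G$,
\[
\frac{\cG(g^{-1}e^{H_j}g')}{\cG(e^{H_j})}\longrightarrow\frac{F_{I,\lambda(\theta)}(g,g')}{F_{I,\lambda(\theta)}(e,e)} .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{green}(ii), the functions on the left are locally uniformly bounded and equicontinuous. Let $F$ be a subsequential limit. Then $F(e,e)=1$, and we check the conditions of Proposition \ref{twosided}.

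Property (a) follows from Proposition \ref{green}(i), as $p$ has compact support. For (b), note that $e^{H_j}$ commutes with $L_I$, and that
\[
e^{-H_j}ne^{H_j}\to e,\qquad e^{H_j}\bar ne^{-H_j}\to e\qquad(n\in N_I,\ \bar n\in\bar N_I).
\]
So (b) follows from Proposition \ref{green}(ii); this is the invariance under limit groups used in \cite{GJT}. Property (c) is Proposition \ref{key}. Hence $F$ is the stated multiple of $F_{I,\lambda(\theta)}$.
\end{proof}

\begin{sequences}
The Martin compactification of $G$ is obtained by adding to $G$ the locally uniform limits of $\cK(\cdot,x)$ as $x\to\infty$, where $\cK(g,x)=\cG(g^{-1}x)/\cG(x)$. Following \cite{GJT}, we describe these limits along special sequences.

Let $x_j=k_je^{H_j}k_j'$ with $k_j,k_j'\in K$, $H_j\in C$ and $|H_j|\to\infty$. We call $(x_j)$ \emph{fundamental} if
\[
k_j\to k,\qquad k_j'\to k',\qquad H_j/|H_j|\to\theta,
\]
and if there is a proper subset $I\subset\Pi$ such that $\ip\alpha{H_j}$ converges for $\alpha\in I$ and tends to $\infty$ for $\alpha\in\Pi\setminus I$. Then $\theta\in C\cap\fa_I$, and the $\fa^I$-component of $H_j$ converges to some $H^I$ with $\ip\alpha{H^I}\ge0$ for $\alpha\in I$.

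Every sequence tending to infinity has a fundamental subsequence. All data $(k,k',I,\theta,H^I)$ as above occur, as one sees from $H_j=H^I+j\theta+\sqrt j\,\rho_I$. To these data we attach the probability measure $\nu$ on $K/M$ which is proportional to the image of
\begin{equation}\label{nu}
v_{I,\lambda(\theta)}(k_1e^{H^I}k')\,dk_1\quad\text{under}\quad K_I\ni k_1\longmapsto kk_1^{-1}M .
\end{equation}
Its support is the face $kK_I/M$.
\end{sequences}

\begin{theorem}\label{martin}
Let $p$ be admissible with $\chi(0)\le1$. Along every fundamental sequence,
\[
\cK(g,x_j)\longrightarrow\frac{h_{\lambda(\theta),\nu}(g)}{h_{\lambda(\theta),\nu}(e)}\qquad\text{locally uniformly in }g .
\]
The Martin boundary consists exactly of these functions. In the subcritical case, two fundamental sequences have the same limit if and only if they have the same $\theta$ and the same $\nu$. In the critical case, this happens if and only if they have the same $\nu$.
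\end{theorem}

\begin{proof}
Put $\lambda=\lambda(\theta)$ and $y=e^{H^I}k'$, and apply Theorem \ref{ratio} to the $\fa_I$-components of the $H_j$. Since the convergence there is locally uniform,
\[
\cK(g,x_j)\longrightarrow F_{I,\lambda}(k^{-1}g,y)/F_{I,\lambda}(k^{-1},y).
\]
By (\ref{Fdef}) and (\ref{nu}), the numerator is a positive multiple of $h_{\lambda,\nu}(g)$. The second claim follows by passing to fundamental subsequences. The last two follow from Lemma \ref{injective} and \ref{choice}.
\end{proof}

For biinvariant $p$, the Martin kernel is a function on $G/K\times G/K$, and the theorem takes a purely geometric form. Recall that the (maximal) Furstenberg compactification of $G/K$ is the closure of $\{g\nu_0:g\in G\}$ among the probability measures on $K/M$, where $\nu_0$ is the $K$-invariant one. The critical case of the following statement is contained in \cite{GJT}.

\begin{corollary}\label{biinv}
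Let $p$ be admissible and $K$-biinvariant, and let $x_jK\to\infty$ in $G/K$.
\begin{enumerate}
\item[\rm(i)] If $p$ is subcritical, $(x_jK)$ converges in the Martin compactification if and only if it converges in both the visual and the Furstenberg compactification.
\item[\rm(ii)] If $p$ is critical, it converges in the Martin compactification if and only if it converges in the Furstenberg compactification.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to compare the limits of fundamental sequences. The visual limit is $\mathrm{Ad}(k)\theta$. The Furstenberg limit is $ke^{H^I}\nu_I$, where $\nu_I$ is the $K_I$-invariant probability measure on $K_I/M$; see \cite{GJT}. With respect to $k\nu_I$, this limit has the density $e^{2\ip{\rho^I}{A(k_1e^{H^I})}}$ at $kk_1^{-1}M$.

On the other hand, $v_{I,\lambda}$ is now right $K$-invariant. Since $A(k_1e^{H^I})\in\fa^I$ and $\lambda,\rho_I\in\fa_I$, the density in (\ref{nu}) is proportional to $e^{\ip{\rho^I}{A(k_1e^{H^I})}}$. The common support of the two measures determines $I$ and $kK_I$, and hence $k\nu_I$. So $\nu$ and the Furstenberg limit determine each other. Finally, once $kK_I$ is known, $\theta$ and $\mathrm{Ad}(k)\theta$ determine each other, because $K_I$ fixes $\theta$. Now apply Theorem \ref{martin}.
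\end{proof}

\begin{example}
Let $G=SL(d,\mathbb R)$ or $SL(d,\mathbb C)$, and let $p$ be any admissible probability density. Then $\kappa(x)$ is the vector of the logarithms of the singular values $s_1\ge\dots\ge s_d$ of $x$, and $K/M$ is the manifold of full flags.

Suppose that $s_i(x_j)/s_{i+1}(x_j)\to\infty$ for all $i$, at arbitrary speeds, that $\kappa(x_j)/|\kappa(x_j)|\to\theta$, and that the flags of left singular vectors converge to $kM$. Then $I=\emptyset$, the measure $\nu$ is a point mass, and
\[
\cK(g,x_j)\longrightarrow u_{\lambda(\theta)}(k^{-1}g)/u_{\lambda(\theta)}(k^{-1}),
\]
whatever the right singular vectors do. If some of the quotients $s_i/s_{i+1}$ stay bounded along a fundamental sequence, the limit is a mixture of such functions over all full flags which refine the limiting partial flag. The right singular vectors then enter through the weight (\ref{nu}).
\end{example}

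\begin{remark}
The spectral radius and the Perron--Frobenius eigenfunctions on $K/M$ also govern Bougerol's local limit theorem \cite{B}, which describes $p_n$ on compact sets. Theorem \ref{ratio} concerns the complementary regime in which the space variable tends to infinity. Our proof uses the continuity of $p$ for the uniform continuity of $\log\cG$, and the compactness of its support for the Harnack inequality. It does not apply to singular step distributions, such as those carried by a lattice of $G$.
\end{remark}

\end{document}
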